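# Special Lagrangians over graphs with junctions in K3-fibred Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chiu and Lin constructed special Lagrangians in collapsing K3-fibred Calabi–Yau threefolds over a single path or loop in the base. We extend their theorems to finite graphs with edges of any genus, ends on nodal fibres, and junctions that carry asymptotically cylindrical models. No transversality assumption is needed. We construct the trivalent junction model for K3 surfaces near an $A_2$ degeneration, and obtain embedded special Lagrangians in compact threefolds that collapse to trivalent graphs. We also construct admissible loops of every positive genus.

## 1. Introduction

Let $X$ be a compact Calabi–Yau threefold with holomorphic volume form $\Omega$. Let $\pi:X\to\mathbb P^1$ be a Lefschetz K3 fibration with one node in each singular fibre. Fix Kähler forms $\omega_X$ on $X$ and $\omega_B$ on $\mathbb P^1$, and let $\omega_t$ be the Ricci-flat metric in $[\omega_X]+t^{-1}\pi^*[\omega_B]$.

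On a smooth fibre $X_y$, let $\omega_y$ be the Ricci-flat metric in $[\omega_X]$, and write $\Omega=dy\wedge\Omega_y$. Put $\omega_{\mathbb C}=\frac i2d\zeta\wedge d\bar\zeta$. An immersion is *special Lagrangian of phase $\theta$* if the Kähler form and $\operatorname{Im}(e^{-i\theta}\Omega)$ pull back to zero.

### Previous results

Donaldson and Scaduto [DS] predicted that balanced gradient graphs in the base are limits of calibrated submanifolds as $t\to0$. The best results I know are the following.

* Chiu and Lin [CL, Theorems 1.1 and 1.2] realise a single path joining two critical values, and a single loop. They pose the problem of constructing compact examples with trivalent vertices. They also leave open whether admissible loops with fibres of higher genus exist.
* Esfahani and Li [EL] construct the trivalent vertex model in $\mathbb C\times M$, where $M$ is an $A_2$ ALE space. Its uniqueness is studied in [BEL].
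* Chiu, Li and Lin [CLL] realise locally planar tropical curves by special Lagrangians in the noncompact space $(\mathbb C^*)^n$.
* Li [Li3] proves compactness theorems in the converse direction, for semi-flat torus fibrations and coassociative K3 fibrations.

### New results

**Definition 1.1.** An *admissible graph of phase $\theta$* is a finite connected graph $\Gamma$ with a continuous map $\gamma:\Gamma\to\mathbb P^1$ that is a smooth immersion on each closed edge. Each vertex is a *leaf* or a *junction*. Leaves are univalent and map to critical values. All other points map to regular values.

Each edge $e$ has a parameter $\tau$ and a closed connected surface $\Sigma_e$. It carries a smooth family of immersions $\iota_{e,\tau}:\Sigma_e\to X_{\gamma(\tau)}$, defined on the closed edge minus its leaves. Write $\iota_e(\tau,p)=\iota_{e,\tau}(p)$. We require the following.

* **(E1)** $\iota_{e,\tau}^*\omega_{\gamma(\tau)}=0$ and $\iota_e^*\operatorname{Im}(e^{-i\theta}\Omega)=0$.
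* **(E2)** If $c$ is a 1-cycle in $\Sigma_e$ and $D_\tau\subset X_{\gamma(\tau)}$ is a smooth family of 2-chains bounding $\iota_{e,\tau}(c)$, then $\int_{D_\tau}\omega_{\gamma(\tau)}$ is constant.
* **(E3)** Near a leaf, $\iota_{e,\tau}$ is an embedded sphere in the vanishing class.
* **(J)** Each junction $v$, with $y=\gamma(v)$, has a *junction model*. This is a connected special Lagrangian immersion of phase $\theta$,
$$F_v:N_v\to(\mathbb C\times X_y,\ a\omega_{\mathbb C}+\omega_y,\ d\zeta\wedge\Omega_y).$$
Outside a compact core, $N_v$ consists of one end $[s_0,\infty)\times\Sigma_e$ for each half-edge at $v$. On that end, $F_v$ approaches $(s,p)\mapsto(s\gamma'(0),\iota_{e,0}(p))$ with all derivatives as $s\to\infty$. Here $\tau$ is measured from $v$.

The graph is *embedded* if $\gamma$ is injective, the half-edges at each junction have distinct directions, and all $\iota_{e,\tau}$ and $F_v$ are embeddings.

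The constant $a>0$ in (J) is immaterial, since dilating $\zeta$ changes it.

Put $Z_e(y)=\int_{\Sigma_e}\Omega_y$. Condition (E1) says that the slices are special Lagrangian and that $e^{-i\theta}Z_e\,dy$ is real along the edge. Given a direction on $e$, we orient $\Sigma_e$ so that this form is positive. Condition (E2) is automatic for spheres. It is the $t$-independent form of the integrability condition in [CL].

Let $L_\Gamma$ be the closed 3-manifold obtained by joining the cores of the $N_v$ with the cylinders $e\times\Sigma_e$ and adding a ball at each leaf.

**Theorem A.** *For every admissible graph of phase $\theta$ and all small $t$, there is a special Lagrangian immersion $\tilde f_t:L_\Gamma\to(X,\omega_t,\Omega)$ of phase $\theta$ with the following properties.*

1. *The set $\pi\tilde f_t(L_\Gamma)$ is within Hausdorff distance $O(t^{1/2})$ of $\gamma(\Gamma)$.*
2. *With the metric induced by $t\omega_t$, the manifold $L_\Gamma$ converges in the Gromov–Hausdorff sense to $\Gamma$, with the length metric induced by the limiting metric on $\mathbb P^1$.*
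3. *If the graph is embedded, then $\tilde f_t$ is an embedding.*

The two theorems of [CL] correspond to one edge with two leaves, and to one edge closed up at a bivalent junction whose model is a cylinder.

Suppose the edges carry spheres, the junctions are trivalent, and the three outgoing classes at each junction sum to zero. Then (J) asks for the three-holed sphere conjectured in [DS]. So for these graphs, Theorem A reduces the Calabi–Yau existence conjecture to the conjecture on the vertex model. The resulting manifold is a connected sum of $b_1(\Gamma)$ copies of $S^1\times S^2$.

The next theorem supplies vertex models. Consider a flat family of polarised K3 surfaces with a fibre $S_0$ whose only singularity is one $A_2$ point. On a nearby smooth fibre $S$, use the Ricci-flat metric in the polarisation class $H$. Let $\Lambda\subset H_2(S;\mathbb Z)$ be the vanishing $A_2$ lattice, and put $Z(\delta)=\int_\delta\Omega_S$. A *root* is a class of square $-2$.

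**Theorem B.** *For each compact $\mathcal K\subset\mathbb C\setminus\mathbb R$, the following holds for all smooth fibres $S$ sufficiently near $S_0$. Let $\alpha_1,\alpha_2,\alpha_3$ be roots of $\Lambda$ with sum zero and $Z(\alpha_2)/Z(\alpha_1)\in\mathcal K$. Then each $\alpha_j$ is represented by an embedded special Lagrangian sphere $\Sigma_j$. Moreover, $\mathbb C\times S$ contains an embedded special Lagrangian three-holed 3-sphere of phase $0$, exponentially asymptotic to the half-cylinders $\mathbb R_+\overline{Z(\alpha_j)}\times\Sigma_j$.*

**Theorem C.** *Each of the following occurs as an embedded admissible graph for a nonempty open set of smooth hypersurfaces of bidegree $(2,4)$ in $\mathbb P^1\times\mathbb P^3$:*

1. *a tripod, with $L_\Gamma\cong S^3$;*
2. *a hexagon with a leg at each of its six corners, with $L_\Gamma\cong S^1\times S^2$;*
3. *for any given $g\ge1$, a loop with fibre of genus $g$, with $L_\Gamma\cong S^1\times\Sigma_g$.*

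*Each is therefore the limit of embedded special Lagrangians for the Ricci-flat metrics $\omega_t$.*

This answers the two questions from [CL] mentioned above. I do not prove that vertex models exist for arbitrary K3 surfaces. I also do not treat edges along which the surfaces degenerate in smooth fibres.

### Method

The approximate solutions follow [DS] and [CL]. The main difficulty in [CL] is that the norm of the inverse of $d+d^*$ grows with the length of the graph. They overcome it with refined estimates for $\omega_t$.

We use instead that both special Lagrangian equations are conservation laws. We measure each error by the size of a *primitive*. In that norm the inverse is uniformly bounded, and the nonlinear terms have explicit quadratic primitives. As a result, the proof needs no convergence rate for $\omega_t$, and it does not use the analysis of [CL].

## 2. Results used

Replacing $\Omega$ by $e^{-i\theta}\Omega$, we assume $\theta=0$. Let $\Omega_t=c_t\Omega$, where $c_t>0$ is determined by $\omega_t^3/6=\frac i8\Omega_t\wedge\bar\Omega_t$. Then $t^{1/2}c_t$ has a positive limit.

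Let $Q=\{\sum q_j^2=1\}\subset\mathbb C^3$, with the Eguchi–Hanson metric $\omega_{EH}=i\partial\bar\partial\sqrt{|q|^2+1}$. Let $\Omega_Q$ be the contraction of $dq_1\wedge dq_2\wedge dq_3$ with the Euler field. The real sphere $S^2\subset Q$ is special Lagrangian of phase $0$.

**Theorem 2.1 (Y. Li [Li1, Li2]).** *The following limits hold in $C^\infty_{\rm loc}$ as $t\to0$.*

**(M1)** *Let $y_t\to y$, a regular value. In a local trivialisation of $\pi$, with the base coordinate written as $y_t+t^{1/2}\zeta$, we have $\omega_t\to a(y)\omega_{\mathbb C}+\omega_y$. Here $a(y)|dy|^2$ is the limiting metric on the base.*

*Near each node there are holomorphic coordinates in which $\pi$ is $y=\sum z_j^2$ and the following hold.*

**(M2)** *With $z=t^{1/3}w$, the forms $t^{-1/3}\omega_t$ converge to an $SO(3)$-invariant Calabi–Yau metric $\omega_{\mathbb C^3}$.*

**(M3)** *Suppose $t^{2/3}\ll|y_t|\ll1$. With $z=\sqrt y\,q$ and $y=y_t+t^{1/2}|y_t|^{1/4}\zeta$, we have $|y_t|^{-1/2}\omega_t\to a(0)\omega_{\mathbb C}+\omega_{EH}$ on $\mathbb C\times Q$.*

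**(M4)** *With $z=\sqrt y\,q$, we have $|y|^{-1/2}\omega_y\to\omega_{EH}$ as $y\to0$.*

This is the qualitative content of Li's gluing theorem. Statement (M4) follows from [Li2, Proposition 2.4]. The approximate metric of [Li2, §2] has the limits (M1)–(M3) by construction. It patches the fibre metrics $\omega_y$ to the rescaled metric $\omega_{\mathbb C^3}$, which is asymptotic to $\mathbb C\times$ Eguchi–Hanson along the vanishing cycles. By [Li2, Theorem 4.1], its relative $C^0$ distance from $\omega_t$ tends to zero. Local estimates for Ricci-flat Kähler metrics improve $C^0$ convergence to smooth convergence.

For the invariance in (M2), the potential of $\omega_{\mathbb C^3}$ is an explicit invariant function plus a term tending to zero at infinity. Its volume form is invariant. The maximum principle for the Monge–Ampère equation then shows that the potential is invariant.

A closed $SO(3)$-invariant 2-form on $\mathbb R^3$ is zero. Hence $\mathbb R^3$ is Lagrangian for $\omega_{\mathbb C^3}$. This is the thimble used in [CL].

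Write $\Omega=G(z)\,dz_1\wedge dz_2\wedge dz_3$ near a node. In the charts (M1), (M2) and (M3), the last with $y_t>0$, the correspondingly rescaled forms $\Omega_t$ converge to positive multiples of
$$d\zeta\wedge\Omega_y,\qquad G(0)\,dw_1\wedge dw_2\wedge dw_3,\qquad G(0)\,d\zeta\wedge\Omega_Q. \tag{2.1}$$

We also use McLean's theorem with parameters [Mc, Ma].

**Lemma 2.2.** *Let $\Sigma$ be a closed connected special Lagrangian in a Calabi–Yau surface. It persists, with varying phase, under small changes of the structure near $\Sigma$ that preserve $\int_\Sigma\omega=0$. The nearby special Lagrangians form a manifold of dimension $b_1(\Sigma)$, depending smoothly on the structure. In a K3 surface, the symplectic areas of 2-chains bounding a basis of $H_1(\Sigma)$ are local coordinates on this manifold.*

An embedded special Lagrangian sphere in a K3 surface is unique in its class. Indeed, after hyperkähler rotation it is an irreducible curve of square $-2$.

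## 3. The approximate solution

Write $L=L_\Gamma$. We define $f_t:L\to X$ to be $\iota_e$ on each edge, with the following changes near the vertices.

### Leaves

In the coordinates of Theorem 2.1, let $T(y)$ be the integral of $\Omega$ over $\sqrt y\,B^3$, where $B^3\subset\mathbb R^3$ is the unit ball. Then $T=y^{3/2}k(y)$, with $k$ holomorphic and $k(0)=\frac{4\pi}3G(0)$. Since $dT=\pm Z_e\,dy$, the function $T$ is real along the edge.

Choose $\phi$ with $\phi^3=k^2/|k(0)|^2$, and replace $(y,z)$ by $(\phi(y)y,\phi(y)^{1/2}z)$. In the new coordinate, $y^3$ is a positive multiple of $T^2$. For a suitable choice of the cube root, the edge therefore lies on the positive real axis, and the new $G(0)$ is real.

This change preserves $q$, and in the limit it only rotates $w$ and $\zeta$ by unit scalars. So (M2)–(M4) still hold. Parametrise the edge near the leaf by $\gamma(\tau)=\tau$.

By (M4), Lemma 2.2 and uniqueness of spheres, we can reparametrise the slices near the leaf so that
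$$\iota_e(\tau,p)=\sqrt\tau\,\exp_p\nu_\tau(p),\qquad p\in S^2\subset Q.$$
Here $\nu_\tau$ is a normal field that is smooth in $\tau>0$ and tends to zero in $C^\infty(S^2)$ as $\tau\to0$.

Let $\chi$ be a cutoff equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Replace $\nu_\tau$ by $\nu_\tau^t=\chi(\tau/\delta_t)\nu_\tau$. For $\tau\le\delta_t$ the image is then a punctured ball in $\mathbb R^3$, and we fill in the origin.

By a diagonal argument, choose $\delta_t\to0$ so slowly that $\delta_t\gg t^{2/3}$ and
$$\sup_\tau\ t^{j/2}\|\partial_\tau^j\nu^t_\tau\|_{C^k(S^2)}\to0\qquad\text{for all }j\ge1,\ k\ge0. \tag{3.1}$$

### Junctions

Centre the base coordinate at $y=\gamma(v)$, and take $a=a(y)$ in (J). Choose a smooth trivialisation $\Psi$ of $\pi$ that is the identity on $X_y$. Put $\Psi_t(\zeta,x)=\Psi(t^{1/2}\zeta,x)$.

By (M1) and (2.1), $\Psi_t^*(\omega_t,\Omega_t)$ converges to the product structure. Let $\epsilon_t(R)$ be the $C^0$ distance between them on $\{|\zeta|\le R^2\}$. Choose $R_t\to\infty$ so slowly that
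$$t^{1/2}R_t^2\to0,\qquad R_t\,\epsilon_t(R_t)\to0. \tag{3.2}$$

Identify each end of $N_v$ with its edge by $\tau=t^{1/2}s$. Put $f_t=\Psi_t\circ F_v$ on the core and for $s\le R_t$. Put $f_t=\iota_e$ for $s\ge R_t+1$.

On $R_t\le s\le R_t+1$, both $F_v$ and $\Psi_t^{-1}\iota_e$ differ from the cylinder $(s\gamma'(0),\iota_{e,0})$ by $o(1)$ in every $C^k$. We interpolate between them along short geodesics, using a fixed cutoff in $s-R_t$.

The construction depends continuously on $(t,R_t,\delta_t)$ in a connected range of parameters. Hence the homotopy class of $f_t$ is independent of $t$.

### Local limits

Let $g_t$ be the metric induced by $f_t$. Fix a function $\hat\tau$ on $\Gamma$ that equals $\tau$ near each leaf, is smooth and positive elsewhere, and equals $1$ outside a small neighbourhood of the leaves. Define
$$r=(\hat\tau+t^{2/3})^{1/4}.$$
This is a smooth function on $L$.

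**Proposition 3.1.** *Let $t_i\to0$, $x_i\in L$ and $r_i=r(x_i)$. Along a subsequence, the structures $(r_i^{-2}\omega_{t_i},r_i^{-3}\Omega_{t_i})$, the maps $f_{t_i}$ and the functions $r/r_i$ converge smoothly on compact sets, based at $x_i$. The limit is a special Lagrangian immersion of phase $0$. Up to scale, it is one of the following:*

* *(a) a junction model;*
* *(b) a cylinder $\mathbb R\times\Sigma$ in $\mathbb C\times X_y$ or in $\mathbb C\times Q$;*
* *(c) $\mathbb R^3\subset(\mathbb C^3,\omega_{\mathbb C^3})$.*

*The limit of $r/r_i$ is $1$ in (a) and (b), and is a multiple of $(1+|w|^2)^{1/4}$ in (c).*

*Proof.* After passing to a subsequence, one of five cases occurs.

If $x_i$ stays in a compact part of some $N_v$, then (M1) gives (a).

If $\tau(x_i)$ tends to an interior point of an edge, then (M1) gives (b).

If $\tau(x_i)$ tends to a junction and $s(x_i)\to\infty$, apply (M1) centred at $\gamma(\tau(x_i))$. The maps $\Psi_tF_v$ and $\iota_e$, where they are used, converge to the same cylinder. So does their interpolation. This gives (b).

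If $\tau(x_i)=O(t_i^{2/3})$ at a leaf, then (M2) gives (c).

If $t_i^{2/3}\ll\tau(x_i)\ll1$ at a leaf, apply (M3) with $y_t=\tau(x_i)$. The field $\nu^t_\tau$ tends to zero, and so do its $\zeta$-derivatives by (3.1). The limit is $\mathbb R\times S^2$.

In the last two cases the phase is $0$ by (2.1), because $G(0)$ is real. ∎

In particular, for small $t$ the map $f_t$ is an immersion. Both $f_t$ and the ambient structure near it have uniformly bounded geometry at scale $r$.

Call $\{\tau\ge t^{2/3},\ s\ge s_0\}$ the *edge part* of $L$, where the first condition applies at leaves and the second at junctions. Fix a metric $h$ on each $\Sigma_e$. Since the sequence in Proposition 3.1 is arbitrary, we have the uniform equivalence
$$g_t\simeq t^{-1}d\tau^2+r^2h\quad\text{on the edge part}. \tag{3.3}$$
Consequently $\operatorname{Vol}(L)\le Ct^{-1/2}$.

Fix $0<\alpha<1$. Let $B_x$ be the unit ball about $x$ for the metric $g_x=r(x)^{-2}g_t$. For a $p$-form $\varphi$, put
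$$|\varphi|_0=\sup|\varphi|_{g_t},\qquad|\varphi|_{k,\alpha}=\sup_x\|r(x)^{-p}\varphi\|_{C^{k,\alpha}(B_x,g_x)}.$$
Orient $L$ by $\operatorname{Re}\Omega$, and write $f_t^*\operatorname{Re}\Omega_t=\rho\operatorname{vol}_{g_t}$. Proposition 3.1 gives
$$|f_t^*\omega_t|_{1,\alpha}+|f_t^*\operatorname{Im}\Omega_t|_{1,\alpha}+|\rho-1|_{1,\alpha}\to0. \tag{3.4}$$

We measure deformations $\eta$ and primitives $\lambda$ in the norms
$$\|\eta\|=|r^{-1}\eta|_{1,\alpha},\qquad\|\lambda\|_*=|r^{-1}\lambda|_0+|d\lambda|_{0,\alpha}.$$

## 4. The errors have small primitives

**Proposition 4.1.** *There are smooth forms $\lambda_t,\beta_t$ on $L$ with*
$$d\lambda_t=f_t^*\omega_t,\qquad d\beta_t=f_t^*\operatorname{Im}\Omega_t,\qquad\|\lambda_t\|_*+\|\beta_t\|_*\to0.$$

We use the following consequence of $L^p$ Hodge theory with $p>3$ [Sc]. On a fixed compact 3-manifold with boundary, every exact form $\sigma$ has a primitive bounded by $C\sup|\sigma|$.

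This lets us *patch* primitives. Suppose two small primitives of the same form differ by an exact form on a collar of fixed shape. The difference is then $du$ with $u$ small. Subtracting $d(\chi u)$, for a cutoff $\chi$ on the collar, joins them into one small primitive.

*Proof.* Let $\sigma$ be either of the two forms, and let $k\in\{2,3\}$ be its degree. By (3.4), it suffices to find a primitive that is uniformly $o(r)$.

**Step 1: integrals over tubes.** Let $\tau_e$ be the midpoint of an edge $e$. For $c$ in a fixed set of cycles giving a basis of $H_{k-1}(\Sigma_e)$, put
$$m_c(\tau)=\int_{[\tau_e,\tau]\times c}\sigma.$$
We claim that $m_c\to0$ uniformly, and that $m_c=0$ in a fixed neighbourhood of each leaf.

At a junction, the region $s_0\le s\le R_t$ contributes $O(R_t\epsilon_t(R_t))=o(1)$, because $F_v$ is special Lagrangian for the product structure. The region $R_t\le s\le R_t+1$ contributes $o(1)$ by (3.4). It remains to consider the rest of the edge.

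Suppose $k=3$. On the rest of the edge, $f_t$ maps each slice into $X_{\gamma(\tau)}$, in the class of $\iota_{e,\tau}$. Integrating $f_t^*\Omega$ over the slices therefore gives $Z_e\gamma'(\tau)\,d\tau$, which is real. So this part contributes exactly zero. For the same reason, $\sigma$ has integral zero over each small ball $\{\tau\le\tau_0\}$ at a leaf.

Suppose $k=2$. An edge with a leaf has $H_1(\Sigma_e)=0$, so there is nothing to prove. On any other edge, $f_t=\iota_e$ on the remaining part. By Stokes' theorem, the integral over $[\tau,\tau']\times c$ is
$$\pm\Big(\int_{D_{\tau'}}\omega_t-\int_{D_\tau}\omega_t\Big).$$
This tends to zero uniformly by (M1) and (E2).

**Step 2: edges.** On the edge part write $\sigma=\sigma'+d\tau\wedge\mu$, where $\sigma'$ and $\mu$ are $\tau$-dependent forms on $\Sigma_e$. Since $\sigma$ is closed, $\partial_\tau\sigma'=d_\Sigma\mu$. The form $\sigma'$ is exact: it is zero if $k=3$, and its integral is $\int_{\Sigma_e}\omega_X=0$ if $k=2$.

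On $(\Sigma_e,h)$, let $\Pi$ be harmonic projection, and let $K$ be $d_\Sigma^*$ composed with the Green operator. Then $d_\Sigma K+Kd_\Sigma=1-\Pi$, and $K$ is bounded on $C^0$. Set
$$\lambda_e=K\sigma'-d\tau\wedge K\mu+M(\tau),\qquad M(\tau)=\int_{\tau_e}^\tau\Pi\mu\,d\tau.$$
Then
$$d\lambda_e=\sigma'+d\tau\wedge(Kd_\Sigma\mu+d_\Sigma K\mu+\Pi\mu)=\sigma.$$

By (3.3) and (3.4), we have $|\sigma'|_h=o(r^k)$ and $|\mu|_h=o(t^{-1/2}r^{k-1})$. Hence the first two terms of $\lambda_e$ have $g_t$-norm $o(r)$.

The harmonic form $M(\tau)$ has periods
$$\int_cM(\tau)=m_c(\tau)-\Big[\int_cK\sigma'\Big]_{\tau_e}^\tau.$$
So $M\to0$ uniformly. It also vanishes near the leaves: for $k=2$ the sphere has no harmonic 1-forms, and for $k=3$ we have $\sigma'=0$ and $m_c=0$. Elsewhere $r$ is bounded below. Thus $\lambda_e=o(r)$.

**Step 3: leaves.** At scale $r\simeq t^{1/6}$, the ball $\{\tau\le2t^{2/3}\}$ is uniformly equivalent to a fixed ball. So $\sigma$ has a primitive $o(r)$ there.

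Its difference from $\lambda_e$ on $\{t^{2/3}\le\tau\le2t^{2/3}\}$ is exact. For $k=2$ this holds because $H^1(S^2)=0$. For $k=3$, both primitives have integral zero over a slice, by Steps 1 and 2. We patch them.

**Step 4: junctions.** Let $A$ be the union of the cores, extended to $s\le s_0+2$. Let $B$ be the union of the edge regions $s\ge s_0+1$, together with the balls at the leaves. We have constructed a primitive $\lambda_B=o(r)$ on $B$. The sets $A$ and $A\cap B$ have fixed geometry up to uniform equivalence.

The map $\pi f_t$ is not surjective, so $f_t^*\pi^*[\omega_B]=0$. Hence $[\sigma]\in H^k(L;\mathbb R)$ is either a fixed class or $c_t$ times a fixed class, where $c_t\to\infty$. Its restriction to $A$ tends to zero by (3.4), and is therefore zero. Choose a primitive $\lambda_A=o(1)$ on $A$.

The class $\kappa_t=[\lambda_A-\lambda_B]\in H^{k-1}(A\cap B)$ tends to zero. The Mayer–Vietoris connecting map, which does not depend on $t$, sends it to $\pm[\sigma]$. So $[\sigma]$ tends to zero, and hence $[\sigma]=0$.

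By exactness, $\kappa_t$ is the difference of the restrictions of classes in $H^{k-1}(A)$ and $H^{k-1}(B)$. Using a fixed linear right inverse, we can choose these classes to tend to zero.

They have closed representatives that are $o(r)$. On $A$, use a fixed basis of closed forms. On a component of $B$ without leaves, $r\simeq1$, and we pull back harmonic forms from $\Sigma_e$. Every other component of $B$ is a ball or $S^3$, and has $H^{k-1}=0$.

Subtract these representatives from $\lambda_A$ and $\lambda_B$. The difference is now exact on $A\cap B$, and we patch. ∎

## 5. A uniform linear estimate

Let $\lambda$ be a smooth 1-form and $\beta$ a smooth 2-form on $L$. By Hodge theory there is a unique 1-form $\eta=P(\lambda,\beta)$ such that
$$\eta-\lambda\ \text{ is exact},\qquad *\eta-\beta\ \text{ is closed}.$$
Indeed, $\xi=\eta-*\beta$ is the $L^2$-orthogonal projection of $\lambda-*\beta$ onto the coclosed forms.

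**Proposition 5.1.** *For small $t$, we have $\|P(\lambda,\beta)\|\le C(\|\lambda\|_*+\|\beta\|_*)$, with $C$ independent of $t$.*

We need a Liouville theorem. Its proof is the classical Saint-Venant energy argument.

**Lemma 5.2.** *Let $N$ be a connected Riemannian 3-manifold consisting of a compact set and finitely many ends $[0,\infty)\times\Sigma_j$, with each $\Sigma_j$ closed and connected. Suppose that on each end the metric is uniformly equivalent to $\ell(s)^2(ds^2+h)$, where $\ell$ grows at most polynomially. Let $u$ be harmonic, with $|du|\le C\ell$ and $\int_{\{s\}\times\Sigma_j}*du=0$ for every $j$. Then $u$ is constant.*

*Proof.* Let $E(s)$ be the Dirichlet energy of $u$ on $N$ truncated at $s$. Let $\bar u_j(s)$ be the mean of $u$ on $\{s\}\times\Sigma_j$. Integration by parts, the flux condition and the Poincaré inequality on $\Sigma_j$ give
$$E(s)=\sum_j\int_{\{s\}\times\Sigma_j}(u-\bar u_j)\,{*du}\le C\ell(s)\sum_j\int_{\{s\}\times\Sigma_j}|du|^2\le CE'(s).$$
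So $E$ either vanishes identically or grows exponentially. The hypotheses bound $E$ by a polynomial. ∎

*Proof of Proposition 5.1.* Put $m=\|\lambda\|_*+\|\beta\|_*$. We first show that on every slice of the edge part,
$$\Big|\int_{\{\tau\}\times\Sigma_e}*\eta\Big|\le Cr^3m. \tag{5.1}$$
The integral of $\beta$ over a slice satisfies this bound. It remains to bound $I_e=\int_{\{\tau\}\times\Sigma_e}*\xi$, which is independent of $\tau$ because $*\xi$ is closed.

If $e$ has a leaf, the slice bounds a ball, so $I_e=0$. Otherwise $r\simeq1$ on $e$. The Cauchy–Schwarz inequality on the middle third of $e$, together with (3.3), gives
$$t^{-1/2}I_e^2\le C\|\xi\|_{L^2}^2\le C\|\lambda-*\beta\|_{L^2}^2\le Cm^2\operatorname{Vol}(L)\le Ct^{-1/2}m^2.$$
This proves (5.1).

Now suppose the proposition fails. Then there are $t_i\to0$ and $\eta_i=P(\lambda_i,\beta_i)$ with $\|\eta_i\|=1$ and $m_i\to0$. Since $d\eta_i=d\lambda_i$ and $d{*\eta_i}=d\beta_i$, the Schauder estimates at scale $r$ give
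$$1\le C\big(|r^{-1}\eta_i|_0+m_i\big).$$
So there are points $x_i$ with $|\eta_i|(x_i)\ge C^{-1}r(x_i)$.

Apply Proposition 3.1 at $x_i$. A subsequence of $r_i^{-2}\eta_i$ converges in $C^1_{\rm loc}$ to a nonzero closed and coclosed form $\eta_\infty$ on the limit $N$. Its norm is bounded by a multiple of the limit of $r/r_i$.

The forms $\eta_i$ and $\lambda_i$ have the same periods, and $r_i^{-2}\lambda_i\to0$ locally uniformly. Therefore $\eta_\infty=du$ for a harmonic function $u$. By (5.1), its flux through each end is zero.

Lemma 5.2 applies to $N$. In cases (a) and (b), take $\ell=1$. In case (c), put $s=|w|^{3/2}$. By (3.3), the metric for $s\ge1$ is uniformly equivalent to $s^{2/3}(ds^2+h)$, and $|du|\le Cs^{1/3}$.

Hence $\eta_\infty=0$, a contradiction. ∎

## 6. Proof of Theorem A

**Existence.** For a 1-form $\eta$ on $L$, put $V_\eta=-J(f_t)_*\eta^\sharp$ and $f_\eta=\exp_{f_t}V_\eta$. Since $\Omega_t$ has type $(3,0)$, we have the exact identities
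$$f_t^*(V_\eta\lrcorner\,\omega_t)=\eta,\qquad f_t^*(V_\eta\lrcorner\operatorname{Im}\Omega_t)=-\rho\,{*\eta}.$$
For any closed form $\Theta$ on $X$, the homotopy formula gives
$$f_\eta^*\Theta-f_t^*\Theta=d\int_0^1f_{u\eta}^*(\partial_uf_{u\eta}\lrcorner\,\Theta)\,du.$$
Define $Q_1$ and $Q_2$ by writing this integral as $\eta+Q_1(\eta)$ for $\Theta=\omega_t$, and as $-*\eta+Q_2(\eta)$ for $\Theta=\operatorname{Im}\Omega_t$. Then
$$f_\eta^*\omega_t=d\big(\lambda_t+\eta+Q_1(\eta)\big),\qquad f_\eta^*\operatorname{Im}\Omega_t=d\big(\beta_t-*\eta+Q_2(\eta)\big). \tag{6.1}$$

Each $Q_j(\eta)$ is a smooth pointwise function of $\eta$ and $\nabla\eta$. By (6.1), so is $dQ_j(\eta)$. At scale $r$, these functions have uniformly bounded derivatives near zero, by Proposition 3.1.

Both $Q_j$ vanish at $\eta=0$. Their linearisations there are $0$ and $(1-\rho){*\eta}$ respectively. With (3.4), it follows that for small $\|\eta\|$ and $\|\eta'\|$,
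$$\|Q_j(\eta)-Q_j(\eta')\|_*\le C\big(o(1)+\|\eta\|+\|\eta'\|\big)\|\eta-\eta'\|. \tag{6.2}$$

Define smooth forms by $\eta_0=0$ and
$$\eta_{n+1}=P\big(-\lambda_t-Q_1(\eta_n),\ \beta_t+Q_2(\eta_n)\big).$$
By Propositions 4.1 and 5.1 and (6.2), for small $t$ this iteration is a contraction on a ball of radius $C(\|\lambda_t\|_*+\|\beta_t\|_*)=o(1)$. So $\eta_n$ converges in $C^{1,\alpha}$ to a form $\eta$ with $\|\eta\|=o(1)$.

By (6.1),
$$f_{\eta_n}^*\omega_t=d(\eta_n-\eta_{n+1}),\qquad f_{\eta_n}^*\operatorname{Im}\Omega_t=d{*(\eta_{n+1}-\eta_n)}.$$
Hence $\tilde f_t=f_\eta$ is a special Lagrangian immersion. The form $\eta$ solves a smooth first-order system with injective symbol, so it is smooth.

**Convergence.** Let $p_t:L\to\Gamma$ collapse each core to its junction and equal $\tau$ elsewhere, with an interpolation on $s_0\le s\le s_0+1$.

Outside the junction regions, $\pi f_t=\gamma p_t$. Inside them, the two maps differ by $O(t^{1/2})$, by (J) and (3.2). In each chart (M1)–(M3) we have $|d\pi|_{\omega_t}\le Ct^{1/2}$ near $f_t(L)$. Therefore
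$$\operatorname{dist}(\pi\tilde f_t,\gamma p_t)\le Ct^{1/2}r. \tag{6.3}$$
This proves (1).

The ratio of the metrics induced by $\tilde f_t$ and $f_t$ tends uniformly to $1$. For the metric $tg_t$, the fibres of $p_t$ have diameter $O(t^{1/2})$. Over compact subsets of open edges, $tg_t$ converges to $\gamma^*(a|dy|^2)$ by (M1). By (3.3), the part of $L$ over an $\varepsilon$-neighbourhood of a vertex has diameter $O(\varepsilon+t^{1/2})$. These facts prove (2).

**Embeddedness.** If the graph is embedded, then $\gamma$ is bi-Lipschitz onto its image. Suppose that along a sequence $t\to0$ we have $\tilde f_t(x)=\tilde f_t(x')$, with $x\ne x'$ and $r(x)\ge r(x')$.

By (6.3), the distance from $p_t(x)$ to $p_t(x')$ is $O(t^{1/2}r(x))$. By (3.3), the $g_t$-distance from $x$ to $x'$ is then $O(r(x))$. After rescaling at $x$, the maps $\tilde f_t$ subconverge in $C^1_{\rm loc}$ to one of the limits in Proposition 3.1, which is an embedding. So they are eventually injective on each compact set. This is a contradiction, and (3) follows. ∎

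## 7. Proof of Theorem B

### Centring trivalent models

**Lemma 7.1.** *Let $M$ be a Calabi–Yau surface. Let $N\subset\mathbb C\times M$ be special Lagrangian of phase $0$, with three ends asymptotic to $(b_j+\mathbb R_+d_j)\times\Sigma_j$. Suppose $d_1$ and $d_2$ are not parallel. Then after a translation of $\mathbb C$ we may take all $b_j=0$.*

*Proof.* Orient each $\Sigma_j$ as a boundary of the truncated $N$, and put $Z_j=\int_{\Sigma_j}\Omega_M$. Then $\sum Z_j=0$ and $d_jZ_j>0$.

Apply Stokes' theorem to $\operatorname{Im}(d\zeta\wedge\Omega_M)=d\operatorname{Im}(\zeta\Omega_M)$. It gives $\sum\operatorname{Im}(b_jZ_j)=0$. Translate so that the first two terms vanish. Then the third vanishes too. So each $b_j$ is a real multiple of $d_j$, and can be absorbed by a shift of the parameter $s$. ∎

### The spheres

After a finite base change, the family has a simultaneous resolution [Hu]. We may therefore identify $H_2(S)$ with $H_2(\tilde S_0)$, where $\tilde S_0$ is the minimal resolution of $S_0$. The lattice $\Lambda$ is spanned by the two exceptional curves. Normalise $\Omega_S$ so that it converges to a nonzero holomorphic form on $\tilde S_0$. Then $Z\to0$ on $\Lambda$.

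On a smooth fibre, a root $\delta$ with $\delta\cdot H=0$ has $Z(\delta)\neq0$. Otherwise Riemann–Roch would make $\pm\delta$ effective of degree zero.

**Lemma 7.2.** *There is $\varepsilon_0>0$ such that the following hold for smooth $S$ near $S_0$.*

1. *Every root $\delta$ with $\delta\cdot H=0$ and $|Z(\delta)|<\varepsilon_0$ lies in $\Lambda$.*
2. *Let $\alpha\in\Lambda$ be a root such that $Z(\delta)/Z(\alpha)\notin(0,1)$ for all roots $\delta\in\Lambda$. Then $\alpha$ is represented by an embedded special Lagrangian sphere.*

*Proof.* The positive three-planes spanned by $H$, $\operatorname{Re}\Omega_S$ and $\operatorname{Im}\Omega_S$ converge, and their orthogonal complements are negative definite. So the roots with $\delta\cdot H=0$ and $|Z(\delta)|\le1$ lie in a fixed finite set.

Choose $\varepsilon_0$ to exclude those whose limiting period is nonzero. For each of the others, $\pm\delta$ is effective on $\tilde S_0$ and has degree zero. It is therefore supported on the exceptional curves. This proves (1).

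For (2), rotate the complex structure of $S$ so that $\alpha$ has type $(1,1)$ and positive degree. By Riemann–Roch, $\alpha$ is the class of an effective divisor. Since $\alpha^2<0$, some irreducible component has negative square. It is a smooth rational curve, and its class $\delta$ is a root.

For the original structure this curve is special Lagrangian. Hence $\delta\cdot H=0$ and $Z(\delta)/Z(\alpha)\in(0,1]$. By (1), $\delta\in\Lambda$. The hypothesis then forces the ratio to be $1$, so this curve is the whole divisor. ∎

If $Z(\alpha_2)/Z(\alpha_1)$ is not real, then (2) applies to all three $\alpha_j$.

For the rest of Theorem B, take any sequence $S_i\to S_0$ along which this ratio has a non-real limit. It suffices to construct the three-holed sphere along a subsequence. Write $(\omega_i,\Omega_i)$ for the structure on $S_i$, with $\Omega_i$ scaled by a positive constant to make it hyperkähler.

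### The bubble

Since the periods converge, the Ricci-flat metrics on $S_i$ have fixed volume and bounded diameter [KT, A]. Let $\varepsilon_i^{-2}$ be the maximum of the curvature. The surfaces $S_i$ contain minimal spheres whose areas tend to zero. So $\varepsilon_i\to0$, by the monotonicity formula.

Rescale by $\varepsilon_i^{-2}$ at a point of maximal curvature. A subsequence converges smoothly to a complete non-flat hyperkähler manifold $M$. It has Euclidean volume growth and square-integrable curvature, so it is ALE [BKN].

By Kronheimer [K], $H_2(M)$ is a nonzero root lattice, no root has zero period vector, and $M$ is determined by its periods. Each root of $M$ gives a root of $S_i$ with periods $O(\varepsilon_i^2)$. Its pairing with $H$ is an integer, and hence is zero. Lemma 7.2(1) now gives $H_2(M)\subset\Lambda$.

Fix a root $\delta$ of $M$. The rescaled period $\varepsilon_i^{-2}Z(\delta)$ converges. The periods of the $\alpha_j$ are comparable, so all three spheres have bounded rescaled area. By monotonicity, they have bounded rescaled diameter.

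Each $\alpha_j$ has nonzero intersection with $\delta$. So each of the three spheres meets a fixed compact cycle representing $\delta$. They therefore lie in a fixed compact part of $M$, and $H_2(M)=\Lambda$.

Thus $M$ is a Gibbons–Hawking ALE space with three centres. Its Kähler form has zero periods, so the centres lie in one level plane of the corresponding moment map. They are not collinear, because the limiting ratio of periods is not real.

We can now apply the following theorem.

**Theorem (Esfahani–Li [EL]).** *For such $M$, the product $\mathbb C\times M$ contains a smooth embedded special Lagrangian three-holed 3-sphere $N$. Its ends are exponentially asymptotic to half-cylinders over the three spheres that lie above the sides of the triangle of centres.*

We arrange phase $0$ by rotating $\mathbb C$. The oriented classes of the ends sum to zero, so they are the $\alpha_j$ or their negatives. After applying $\zeta\mapsto-\zeta$ if necessary, and then Lemma 7.1, the ends are asymptotic to $\mathbb R_+d_j\times\Sigma_j$, where $d_j=\overline{\int_{\alpha_j}\Omega_M}$.

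### Perturbing the model

The manifold $N$ projects into a compact subset of $M$. On a fixed neighbourhood of that subset, regard the rescaled structures $(\omega_i,\Omega_i)$ as converging smoothly to the structure of $M$.

By Lemma 2.2, the special Lagrangian spheres $\Sigma_j^i$ converge to $\Sigma_j$. Choose compactly supported diffeomorphisms $\psi_{ij}\to\mathrm{id}$ that carry $\Sigma_j$ to $\Sigma_j^i$. Put $d_j^i=\overline{\int_{\alpha_j}\Omega_i}$ and
$$T_{ij}(\zeta,p)=\big(d_j^i\zeta/d_j,\ \psi_{ij}(p)\big).$$
Using fixed cutoffs on $N$, interpolate to obtain maps $T_{i,x}$, for $x\in N$, that equal the identity on the core and $T_{ij}$ far out on the $j$-th end. Define
$$F_{i,\eta}(x)=T_{i,x}\big(\exp_x(-J\eta^\sharp)\big),\qquad\Phi_i(\eta)=F_{i,\eta}^*\big(\omega_{\mathbb C}+\omega_i,\ \operatorname{Im}(d\zeta\wedge\Omega_i)\big).$$
Here $\exp$, $J$ and $\sharp$ refer to the limiting structure. Define $\Phi_\infty$ in the same way from the limiting structure, with $T=\mathrm{id}$.

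Fix a small $\mu>0$. Let $C^{k,\alpha}_{-\mu}$ be the Hölder space of forms that decay like $e^{-\mu s}$. Let $\mathcal Z$ be the space of pairs in $C^{1,\alpha}_{-\mu}$ consisting of a closed 2-form and a 3-form of integral zero.

On the $j$-th end, the pull-backs of the ambient forms by $T_{ij}$ are translation invariant and vanish on the asymptotic cylinder. They converge smoothly as $i\to\infty$. Hence $\Phi_i$ maps a fixed ball in $C^{2,\alpha}_{-\mu}$ to $C^{1,\alpha}_{-\mu}$, and $\Phi_i\to\Phi_\infty$ in $C^1$ on that ball.

The values lie in $\mathcal Z$. This follows from Stokes' theorem, because $\operatorname{Im}(\zeta\Omega_i)$ vanishes on $\mathbb R_+d_j^i\times\Sigma_j^i$.

We have $\Phi_\infty(0)=0$ and $D\Phi_\infty(0)\eta=(d\eta,-d{*\eta})$. We show that this derivative has a bounded right inverse.

Let $(\sigma,\varphi)\in\mathcal Z$. Integration from infinity gives a decaying primitive of $\sigma$ on each end. The end spheres generate $H_2(N)$, so $\sigma$ is exact on $N$. Since $H^1(S^2)=0$, the primitives patch to a primitive $\lambda\in C^{1,\alpha}_{-\mu}$.

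On a connected asymptotically cylindrical manifold, with $\mu$ small, the equation $\Delta u=f$ is solvable for every $f\in C^{0,\alpha}_{-\mu}$ of integral zero, with a bound for $du$ in $C^{1,\alpha}_{-\mu}$ [LM, Ma]. So we can solve
$$d{*du}=-\varphi-d{*\lambda}.$$
Then $\eta=\lambda+du$ maps to $(\sigma,\varphi)$. Elliptic estimates bound it in $C^{2,\alpha}_{-\mu}$.

The implicit function theorem now gives $\eta_i\to0$ with $\Phi_i(\eta_i)=0$. By elliptic regularity, $\eta_i$ is smooth and all its derivatives decay exponentially. The map $F_{i,\eta_i}$ is close to the embedding $N$ on compact sets. Its ends are small graphs over three diverging half-cylinders. So it is an embedding. Undoing the rescaling proves Theorem B. ∎

## 8. Proof of Theorem C

Use affine coordinates $y$ on $\mathbb P^1$ and $(u,v,w)$ on $\mathbb P^3$. A smooth hypersurface $\{F=0\}$ of bidegree $(2,4)$ is Calabi–Yau, with
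$$\Omega=dy\wedge\operatorname{Res}\frac{du\wedge dv\wedge dw}F.$$
Every Kähler class restricts on the fibres to a multiple of the hyperplane class.

A generic $F$ defines a conic in the space of quartics that meets the discriminant transversally at smooth points. So the total space is smooth, and each singular fibre has one node [V, Chapter 2]. It therefore suffices to construct the graphs for the generic members of a nonempty open set of polynomials.

### Two model graphs

For $m=1$ or $m=4$, consider the threefold
$$UV+W^3-3Y^mW+2=0, \tag{8.1}$$
fibred over the $Y$-line. It has Lefschetz critical points over $Y^{3m}=1$.

The second homology of a smooth fibre is the $A_2$ lattice. Its roots correspond to ordered pairs of zeros $W_a,W_b$ of the cubic. The residue form is $\pm\,dU\wedge dW/U$, so their periods are $2\pi i(W_a-W_b)$.

Let $Y$ be real with $0\le Y^m<1$. The cubic has a negative real zero $W_0$ and two conjugate zeros $W_\pm$, with real part $-W_0/2>0$. These three points are not collinear.

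The root $\alpha_1$ with period $2\pi i(W_--W_+)=4\pi\operatorname{Im}W_+>0$ vanishes at $Y^m=1$. So $Z(\alpha_1)\,dY$ is real along $[0,1]$ if $m=1$, and along $[-1,1]$ if $m=4$.

Let $\xi=e^{2\pi i/3}$. The symmetry $(W,Y)\mapsto(\xi W,\xi^{-1}Y)$ preserves (8.1) and $W\,dY$. It produces two more segments of phase $0$, labelled by roots $\alpha_2$ and $\alpha_3$. At $Y=0$ it permutes the zeros cyclically, so $\alpha_1+\alpha_2+\alpha_3=0$.

For $m=1$, the three segments form a tripod.

For $m=4$, they are three diameters of the unit disc. Near $0$, put
$$h_j=\operatorname{Im}\int_0^YZ(\alpha_j)\,dY.$$
Then $h_1+h_2+h_3=0$, and $(h_1,h_2)$ are local coordinates. The diameters are the curves $h_j=0$. For small $c>0$, delete their parts inside the hexagon $\{\max|h_j|<c\}$ and add its boundary. A side on $h_j=\pm c$ has phase $0$ for the root $\alpha_j$.

At the corner $(c,-c,0)$, the outgoing directions are $(1,-1,0)$, $(0,1,-1)$ and $(-1,0,1)$. These sum to zero. In the $Y$-plane, each direction is a positive multiple of the conjugate period of its oriented label $\pm\alpha_j$. Up to scale, the only real relation among the $Z(\alpha_j)$ is that their sum is zero. So the three signs agree, and the outgoing labels sum to zero. The other corners are obtained by permuting the $h_j$.

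Both graphs therefore have the following properties.

* **(i)** At each junction, the outgoing roots sum to zero, and their periods are pairwise non-parallel.
* **(ii)** Along a closed edge with label $\alpha$, for each root $\delta\neq\pm\alpha$, the ratio $Z(\delta)/Z(\alpha)$ stays in a compact subset of $\mathbb P^1\setminus[0,1]$.

### Transplanting the graphs to compact threefolds

Let $q(u,v,w)$ be a generic quartic form. By Bertini's theorem, the projective quartic $S_0=\{uv+w^3+q=0\}$ is smooth except for an $A_2$ point at the origin. For $\varepsilon>0$ put
$$F_\varepsilon=uv+w^3+q+2\varepsilon^3+\begin{cases}-3yw,&m=1,\\ y^2(u+3vw),&m=4.\end{cases}$$
Let $F$ be any generic polynomial of bidegree $(2,4)$ whose coefficients are within $\varepsilon^{10}$ of those of $F_\varepsilon$.

Substitute $(u,v,w,y)=(\varepsilon^2U,\varepsilon V,\varepsilon W,\varepsilon^{2/m}Y)$. As $\varepsilon\to0$, the polynomial $\varepsilon^{-3}F$ converges to the left side of (8.1). For $m=4$ this holds after shifting $U$ and $V$, using
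$$UV+Y^2(U+3VW)=(U+3Y^2W)(V+Y^2)-3Y^4W.$$

The fibres over $|Y|\le2$ converge to $S_0$, and the roots of the model become the roots of $\Lambda$. Their periods, divided by $\varepsilon$, converge uniformly to the model periods. In this region a fibre is singular only where one of these periods vanishes. So the critical values converge to those of (8.1), with the same vanishing classes.

We move the leaves to the new critical values. We take the positions of the junctions and the phase $\theta$ as unknowns, and impose one equation for each edge:
$$E_e:=\operatorname{Im}\Big(e^{-i\theta}\int_eZ_e\,dY\Big)=0. \tag{8.2}$$
After division by $\varepsilon$, these equations converge in $C^1$ to those of the model.

In the model their differentials are independent. Suppose $\sum a_e\,dE_e=0$. Varying a junction $v$ gives $\sum_{e\ni v}a_eZ_e(v)=0$, where the edges are oriented outwards. By (i), the three numbers $a_e$ at $v$ are equal. By connectedness, all the $a_e$ are equal. Since $\partial_\theta E_e<0$ for every $e$, they are all zero.

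Hence, for small $\varepsilon$, the system (8.2) has a solution near the model graph.

Near a closed model edge that joins two junctions, $\int Z_e\,dY$ is a holomorphic coordinate. Near an edge with a leaf, so is $\big(\int_{\rm leaf}Z_e\,dY\big)^{2/3}$, because $Z_e^2$ has a simple zero at the leaf. In either case the edge is a straight segment in this coordinate.

The corresponding coordinates for $F$, suitably rescaled, converge to these. Join the new endpoints by straight segments in them. By (8.2), this gives a graph of phase $\theta$. It is $C^1$-close to the model, so it is embedded in the base.

By (ii) and Lemma 7.2, every slice class is represented by an embedded special Lagrangian sphere. These spheres form smooth families, by Lemma 2.2 and uniqueness. So (E1)–(E3) hold. By (i) and Theorem B, each junction has an embedded model that is a three-holed sphere. This proves (1) and (2).

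### Loops of every genus

Fix $g\ge1$. For a quartic K3 surface, the lattice $H^\perp$ contains a hyperbolic plane. So it contains a primitive class $\kappa$ with $\kappa^2=2g-2$.

For $\delta\in H^\perp\setminus\mathbb Z\kappa$, the ratio $Z(\delta)/Z(\kappa)$ is a nonconstant meromorphic function on the period domain. Hence we can choose a smooth quartic $S=\{q_0=0\}$ for which none of these ratios is real.

Rotate the complex structure so that $\kappa$ has type $(1,1)$ and positive degree. The Picard group is then $\mathbb Z\kappa$. Every member of $|\kappa|$ is irreducible, and $\dim|\kappa|\ge g$. The system has no base points. For $g=1$ this is because $\kappa^2=0$, and for $g\ge2$ it is Saint-Donat's theorem [Hu, Chapter 2]. A general member is an embedded special Lagrangian $\Sigma\subset S$ of genus $g$. This argument follows [CL, §2].

Let $F$ be a generic polynomial of bidegree $(2,4)$ close to $y\,q_0$. Over the annulus $\frac12<|y|<2$, all fibres are uniformly close to $S$.

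Fix 2-chains in $S$ that bound a basis of $H_1(\Sigma)$. By Lemma 2.2, each of these fibres contains a unique special Lagrangian $\Sigma_y$ near $\Sigma$ for which the corresponding chains have the same symplectic areas as in $S$. This is a smooth single-valued family over the annulus, and it satisfies (E2) along every path.

Its period $Z(y)$ is holomorphic and close to $Z_0/y$, where $Z_0\ne0$. Put $I=\oint Z\,dy$. The function
$$x(y)=\exp\Big(\frac{2\pi i}{I}\int_1^yZ\,dy\Big)$$
is single-valued and close to $y$. So $\{|x|=1\}$ is an embedded loop, and $I^{-1}Z\,dy$ is real along it.

The surfaces $\Sigma_y$ over this loop satisfy (E1) with phase $\arg I$. Insert one bivalent junction with the cylinder as its model. This gives an embedded admissible graph with $L_\Gamma\cong S^1\times\Sigma_g$, which proves (3). The last assertion of Theorem C follows from Theorem A. ∎
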